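\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cAbar}{\overline{\mathcal{A}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Art}{Art}
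\DeclareMathOperator{\Triv}{Triv}
\DeclareMathOperator{\inv}{inv}

\title{A reciprocity law for the $p$-torsion of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be a prime power, prime to $6$, which exactly divides $p+1$. Let $A$ be a semistable principally polarized abelian variety, ordinary at $p$, over a number field containing $\zeta_n$. We prove that the arithmetic Chern--Simons invariant of $A[p]$ is the Artin symbol, in a fixed cyclic extension of $\Q(\zeta_n)$, of a ray class formed from the Hodge bundle and the Hasse invariant of $A$. This imposes a global condition, the same in every dimension, on the Galois representations which come from abelian varieties. As an application, for every $g$ and for a set of primes $p$ of density one, we construct a number field $K$ and a surjective representation $G_K \to \GSp_{2g}(\F_p)$ which comes from an abelian variety over every completion of $K$, but not over any extension of $K$ of degree less than $n$.
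\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and $p$ an odd prime. The $p$-torsion of a principally polarized abelian variety $A/K$ of dimension $g$ carries a representation
$$\rhobar: G_K \rightarrow \GSp_{2g}(\F_p)$$
with cyclotomic similitude character. Which representations of this shape occur? Each of them defines a twist $\cA_g(\rhobar)$ of the Siegel modular variety of level $p$, and the question asks when this twist has a $K$-point. Such points, and especially those which are ordinary at $p$, are what allows one to change primes in proofs of modularity.

For $(g,p) = (2,3)$, every twist is unirational \cite[\S10.2]{BCGP}, although Calegari and Chidambaram \cite{CC} showed that it is usually not rational. For larger $(g,p)$ there are twists without points \cite{Cal06,Chi}; the obstructions found in these papers are local. For $g=1$, Freitas and Mocanu \cite{FrM} have given counterexamples to the Hasse principle among the twists attached to elliptic curves with complex multiplication. In this paper we find a \emph{global} law satisfied by $A[p]$ in every dimension.

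Fix a prime $\ell \ge 5$ dividing $p+1$, and let $n$ be the largest power of $\ell$ dividing $p+1$. Fix a primitive $n$th root of unity $\zeta$, let $E = \Q(\zeta)$, and suppose that $K \supset E$. Call a representation $V$ of $G_K$ over $\F_p$ \emph{admissible} if every inertia group acts through a group of order prime to $\ell$. The group $H^3(\GL_N(\F_p),\Z/n)$ is cyclic of order $n$ for $N \ge 2$. Following Kim \cite{Kim}, a generator gives each admissible $V$ an \emph{arithmetic Chern--Simons invariant}
$$\CS(V) \in \Z/n,$$
whose definition we recall in \S\ref{sec:CS}. If $A/K$ is semistable and ordinary above $p$, then $A[p]$ is admissible. (Ordinary means that the abelian part of the reduction is ordinary.)

Such an $A$ has a second invariant. Let $\omega_A$ be the line bundle of invariant $g$-forms on its N\'eron model. At a place $v \mid p$, the Hasse invariant $\Ha$ is a basis of $\omega_A^{p-1}$ modulo $v$. Call a generator $\eta_v$ of $\omega_A \otimes \cO_v$ \emph{normalized} if either $v \nmid p$, or $\Ha/\eta_v^{p-1}$ is an $n$th power in the residue field. Normalized generators exist because $p-1$ is prime to $n$. For a nonzero invariant $g$-form $\eta$ over $K$, the idele $(\eta/\eta_v)_v$ defines an element
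$$h(A) \in \mathrm{Cl}_{\mathfrak{m}}(K)/n, \qquad \mathfrak{m} = \textstyle\prod_{v \mid p} v,$$
of the ray class group modulo $n$th powers. It is independent of all choices.

Finally, there is a unique cyclic extension $F/E$ of degree $n$ which is unramified outside $p$ and Galois over $\Q$, and such that $\Gal(E/\Q)$ acts on $\Gal(F/E)$ by the inverse of the cyclotomic character. It is totally ramified above $p$ (Lemma~\ref{lemma:F}).

\begin{theorem} \label{thm:main}
There is an isomorphism $\kappa: \Gal(F/E) \rightarrow \Z/n$ with the following property. Let $K \supset E$ be a number field, and let $A/K$ be a semistable principally polarized abelian variety, of any dimension, which is ordinary above $p$. Then
$$\CS(A[p]) = \kappa\big(\Art_K(h(A))|_F\big).$$
\end{theorem}

The left side depends only on the Galois module $A[p]$, and the right side only on the differential forms of $A$. For example, the curve $A_t: y^2 + xy = x^3 - t$, with $0 \ne t \in \cO_E$, is semistable and minimal everywhere. Its Hasse invariant is
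$$H(t) = \sum_{0 \le m < p/6} \frac{(6m)!}{m!\,(2m)!\,(3m)!}\, t^m.$$
If $H(t)$ is prime to $p$, then Theorem~\ref{thm:main} reads
$$\CS(A_t[p]) = \frac{1}{2} \sum_{\mathfrak{p} \mid p} \log_{\mathfrak{p}} H(t),$$
where $\log_{\mathfrak{p}}: (\cO_E/\mathfrak{p})^{\times} \twoheadrightarrow \Z/n$ is the discrete logarithm given by $\kappa$ and the local Artin map.

Over a field containing $F$, the law becomes an obstruction.

\begin{theorem} \label{thm:obs}
Suppose that $K \supset F$. Let $A/K$ be an abelian variety which is potentially ordinary above $p$ and for which $A[p]$ is admissible. Then $\CS(A[p]) = 0$.
\end{theorem}

This obstruction cannot be detected locally. It also survives extensions of small degree and the addition of other abelian varieties.

\begin{theorem} \label{thm:hasse}
For every $g \ge 1$, there are a number field $K$ and a surjective representation $\rhobar: G_K \rightarrow \GSp_{2g}(\F_p)$ with cyclotomic similitude character such that the following hold.
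\begin{enumerate}
\item The variety $\cA_g(\rhobar)$ has points over every completion of $K$. Above $p$, it has points with good ordinary reduction.
\item Let $A$ and $B$ be semistable abelian varieties over a finite extension $K'/K$, both ordinary above $p$, where $B$ may be zero. If $A[p]$ and $\rhobar|_{G_{K'}} \oplus B[p]$ have the same semisimplification, then $n$ divides $[K':K]$.
\item If $p - 1 > n^2\,|\GL_{2g}(\F_3)|$, then $\rhobar$ is not the $p$-torsion of any abelian variety over any extension of $K$ of degree less than $n$, even up to semisimplification.
\end{enumerate}
\end{theorem}

If $p+1$ has three distinct prime factors which are at least $5$, one can take $n \le (p+1)^{1/3}$. So for fixed $g$, the inequality in (3) can be met for a set of primes $p$ of density one, and with $n$ as large as one likes.

We do not treat the parts of the Chern--Simons invariant belonging to $2$, $3$, or the divisors of $p-1$. The field $K$ in Theorem~\ref{thm:hasse} is not explicit, and our method gives no obstruction over $\Q$.

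The main input is an identity in the \'etale cohomology of the moduli stack $\cA_g$ (Theorem~\ref{thm:universal}). It says that the degree three characteristic class of $A[p]$ is the cup product of the Hodge class with one Galois cohomology class, which cuts out $F$. Most of the work lies in extending this identity to the boundary and to the fibres in characteristics $\ell$ and $p$.

\subsection{Acknowledgments}
Several ideas are borrowed. The invariant is due to Kim \cite{Kim}, and its expression as a sum of local terms to Chung, Kim, Kim, Park and Yoo \cite{CKKPY}. The use of abelian varieties with a cyclic group action to compute Galois actions on the cohomology of $\cA_g$ comes from Feng, Galatius and Venkatesh \cite{FGV}. Abdurrahman and Venkatesh \cite{AV} relate a mod $2$ class of the same kind to central $L$-values over function fields. Pan and Petrov \cite{PP} relate the odd characteristic classes of $p$-adic local systems to Hodge classes over $p$-adic fields, and Theorem~\ref{thm:universal} is a global, prime-to-$p$ analogue of that relation. The first step of \S\ref{sec:twists} follows \cite[Prop.~3.2]{Cal12}.

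\section{Strategy}

We shall show that the characteristic class of $A[p]$ is trivialized, in an essentially canonical way, by a choice of invariant $g$-form $\eta$. We then show that, at a place where $\eta$ is normalized, this trivialization is the unramified one, up to a constant. Theorem~\ref{thm:main} follows by rescaling $\eta$ at each place and adding up.

Put $\Lambda = \Z/n$. Cohomology has coefficients in $\Lambda$ unless others are shown. We use repeatedly that $\ell$ is prime to $6p(p-1)$.

\subsection{The Chern--Simons invariant} \label{sec:CS}
Fix an element of order $n$ in $\F_{p^2}^{\times} \subset \GL_2(\F_p)$. It generates a Sylow $\ell$-subgroup $C \simeq \Z/n$, which lies in $\SL_2(\F_p)$ and on which the normalizer acts by $\pm 1$. Let $y \in H^1(C)$ be the identity, and let $\beta$ be the Bockstein for $\Z/n^2 \rightarrow \Z/n$. By Quillen \cite{Qui}, the inclusion $\GL_2(\F_p) \subset \GL_N(\F_p)$ is an isomorphism on mod $\ell$ cohomology in degrees at most $6$. Hence, for $N \ge 2$,
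$$H^1(\GL_N(\F_p)) = H^2(\GL_N(\F_p)) = 0, \qquad H^3(\GL_N(\F_p)) \simeq H^3(C).$$
Let $c$ be the generator which restricts to $y \cup \beta y$.

Let $Y$ be a scheme, a Deligne--Mumford stack, a complex orbifold, or the classifying space of a group. A local system $V$ of $\F_p$-vector spaces on $Y$ then has a class $c(V) \in H^3(Y)$. A \emph{trivialization} of $c(V)$ is an element of the relative cohomology group $H^3(\GL_N(\F_p),Y)$ of the classifying map which maps to $c$. When $Y$ is the spectrum of a field, this amounts to a Galois cochain $b$ with $db = c(V)$, taken modulo coboundaries. The set $\Triv(Y,V)$ of trivializations is compatible with pullback. It is nonempty if and only if $c(V) = 0$, and it is then a torsor under $H^2(Y)$. We need two further properties.

First, a parabolic subgroup of $\GL_N(\F_p)$ has the same cohomology as its Levi quotient, and this vanishes in degrees $1$ and $2$. So for $V' \subset V$ we have
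\begin{equation} \label{eq:add}
c(V) = c(V') + c(V/V'), \qquad \Triv(Y,V) = \Triv(Y, V' \oplus V/V'),
\end{equation}
the latter identification being compatible with pullback. Adding a constant summand to $V$ changes neither $c(V)$ nor $\Triv(Y,V)$.

Second, trivializations have residues. Let $D$ be a smooth divisor in a smooth $Y$ of characteristic zero, or the special fibre of a smooth $Y$ over a discrete valuation ring in which $\ell$ is invertible. If $V$ is defined on $Y$, then the localization sequence and purity attach to $b \in \Triv(Y \setminus D, V)$ a class
$$\partial b \in H^3_D(Y) = H^1(D,\Lambda(-1)).$$
It vanishes if and only if $b$ extends to $Y$, and its image in $H^3(Y)$ is $\pm c(V)$. We have $\partial(b+z) = \partial b + \partial z$ for $z \in H^2(Y \setminus D)$. Residues commute with pullback, up to the multiplicity of the pulled back divisor.

Now let $K \supset E$, and let $V$ be admissible. Since $H^3(K) = 0$, we may choose $b \in \Triv(K,V)$. At a finite place $v$, the group $G_{K_v}$ acts through an extension of $\widehat{\Z}$ by a finite group of order prime to $\ell$. This extension has no cohomology in degrees $2$ and $3$, so it carries a unique trivialization. Let $b_v^{\ur} \in \Triv(K_v,V)$ be its pullback. Using $\zeta$ to identify $\Lambda$ with $\mu_n$, we have $\inv_v: H^2(K_v) \simeq \Lambda$, and we put
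$$\CS(V) = \sum_v \inv_v (b - b_v^{\ur}).$$
The sum is finite because $b$ spreads out over an open subset of $\Spec \cO_K$. It is independent of $b$ by global reciprocity. For unramified $V$, it is Kim's invariant up to sign \cite[\S4]{CKKPY}. The same formula defines a linear functional on $H^3$ of any finite Galois group whose inertia groups have order prime to $\ell$. So $\CS$ is additive in exact sequences, by~\eqref{eq:add}. Since restriction multiplies local invariants by local degrees,
\begin{equation} \label{eq:res}
\CS(V|_{G_{K'}}) = [K':K]\,\CS(V).
\end{equation}

\subsection{The cohomology of the compactification}
Let $g \ge 4$. Write $\cA$ for the moduli stack $\cA_g$, and $\lambda \in H^2(\cA,\mu_n)$ for the Chern class of the Hodge line bundle $\omega$. We use two facts from topology.
\begin{itemize}
\item $H^1(\cA_{\C}) = 0$, and $H^2(\cA_{\C},\mu_n)$ is free of rank one on $\lambda$; see \cite{Put}.
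\item $H^i(\GL_N(\Z)) = 0$ for $i = 1,2,3$ and $N$ large. This follows from homological stability \cite{vdK}, since $K_1(\Z)$, $K_2(\Z)$, $K_3(\Z)$ have orders $2$, $2$, $48$ \cite{LS}.
\end{itemize}

We next recall the toroidal compactifications \cite[IV.5.7, IV.6.7, V.5.8]{FC}. Fix a smooth projective admissible decomposition of the cone of positive semidefinite forms with rational radical. It gives a smooth proper stack $\cAbar$ over $\Z$, carrying a semiabelian scheme $\cG$. In level $p$, it gives a smooth projective scheme $X$ over $\Z[\zeta_p,1/p]$. Both have geometrically connected fibres. Put
$$k = \Q(\zeta_p), \qquad \cX = [X/\Sp_{2g}(\F_p)].$$
The stack $\cX$ is obtained from $\cAbar$ by extracting $p$th roots of the branches of the boundary. It contains $\cA$, and the universal $p$-torsion extends tautologically to a local system $\cV$ on $\cX$. The boundary components $D_\sigma$ of $\cX_k$ are geometrically irreducible. They are indexed by the $\GL_g(\Z)$-orbits of rays $\sigma$ in the decomposition.

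\begin{lemma} \label{lemma:top}
We have $H^1(\cX_{\C}) = 0$, and $H^2(\cX_{\C},\mu_n)$ is free on $\lambda$ and the classes $[D_\sigma]$. Moreover, $c(\cV) = 0$ in $H^3(\cX_{\C})$.
\end{lemma}

\begin{proof}
The first sentence follows from the localization sequence.

On $\cA_{\C}$, the local system $\cV$ is the reduction of $M = H_1(A,\Z)$. After we add a large constant summand, the unique trivialization on $\GL_N(\Z)$ pulls back to a trivialization $b$ on $\cA_{\C}$. Removing a closed substack of codimension two is injective on $H^3$. So it is enough to show that $b$ has no residue along the smooth locus of the boundary.

Take a punctured tubular neighbourhood of a component of this locus. The small loop $\gamma$ around the divisor is central in its fundamental group. It acts on $M$ with $(\gamma-1)^2 = 0$ and $\gamma \equiv 1 \bmod p$. The monodromy on the neighbourhood therefore lies in the stabilizer
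$$P = U \rtimes (\GL_a(\Z) \times \GL_{a'}(\Z))$$
of the direct summand $\ker(\gamma-1)$, and $\gamma$ lies in $pU$. By adding constant summands to both the sub and the quotient, we may take $a$ and $a'$ as large as we wish.

We claim that $H^2(P) = 0$. The Levi subgroup has no $H^2$. Its cohomology with coefficients in $H^1(U)$ vanishes, because the central element $(-1,1)$ acts by $-1$. Its diagonal matrices have no invariants in $H^2(U) = \wedge^2 H^1(U)$. This proves the claim, so $P$ carries only one trivialization.

On the other hand, $P/pU$ is an extension of the Levi subgroup by a finite $p$-group, so $H^3(P/pU) = 0$. The trivialization on $P$ is thus pulled back from $P/pU$. Since $\gamma \in pU$, the $P/pU$-torsor extends over the divisor, and hence so does $b$.
\end{proof}

\begin{theorem} \label{thm:universal}
There is a unique class $\kappa \in H^1(\Q,\Lambda(-1))$ such that
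$$c(A[p]) = \kappa \cup c_1(\omega_A) \quad \text{in } H^3(S)$$
for every principally polarized abelian scheme $A$ over a Deligne--Mumford stack $S$ over $\Q$. Moreover, $c(\cV) = \kappa \cup \lambda$ in $H^3(\cX_k)$.
\end{theorem}

\begin{proof}
The field $\Q$ has $\ell$-cohomological dimension two. By the Hochschild--Serre spectral sequence, cup product with $\lambda$ therefore identifies $H^1(\Q,\Lambda(-1))$ with the kernel of $H^3(\cA_{\Q}) \rightarrow H^3(\cA_{\C})$. This kernel contains $c(\cV)$, which defines $\kappa$. Taking the product with a fixed elliptic curve over $\Q$ shows that $\kappa$ is independent of $g$, and that the formula also holds for $g < 4$.

The same argument over $k$, together with Lemma~\ref{lemma:top}, gives
$$c(\cV) = \kappa \cup \lambda + \sum_\sigma \kappa_\sigma \cup [D_\sigma], \qquad \kappa_\sigma \in H^1(k,\Lambda(-1)).$$
We must show that each $\kappa_\sigma$ is zero. Let $\phi$ be the function on the lattice points of the cone which is additive on each cone of the decomposition and takes the value $\kappa_\sigma$ on the generator of each ray $\sigma$.

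A wall between two maximal cones corresponds to a toric curve $\mathbf{P}^1_k \rightarrow X$ lying over the standard zero-dimensional cusp. Along this curve $\cG$ is a split torus, so $\lambda$ pulls back to zero. So does $c(\cV)$, because $\cV$ is trivial on $X$. Hence
$$\sum_\sigma \kappa_\sigma \deg(D_\sigma|_{\mathbf{P}^1}) = 0.$$
By the usual formula for intersection numbers on a toric variety, this says that $\phi$ is linear across the wall.

It follows that $\phi$ is the restriction of a $\GL_g(\Z)$-invariant homomorphism on the lattice of symmetric matrices. Such a homomorphism to a $\Lambda$-module is zero. Indeed, it kills $e_{ij}+e_{ji}$ for $i \ne j$ by a change of sign, and it then kills $2e_{ii}$ by an elementary transformation.
\end{proof}

Let $\cT \rightarrow \cX$ be the $\Gm$-torsor of bases of $\omega$, and let $\cT^{\circ}$ be its part over $\cA$. The Gysin sequence gives
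\begin{equation} \label{eq:gysin}
H^1(\cT_{\C}) = 0, \qquad H^1(\cT^{\circ}_{\C}) = H^2(\cT^{\circ}_{\C}) = 0.
\end{equation}
Since $\lambda$ vanishes on $\cT$, Theorem~\ref{thm:universal} allows us to fix $b \in \Triv(\cT_k,\cV)$. Let $A$ be a principally polarized abelian variety of dimension $g$ over a field $L \supset k$, and let $\eta$ be a basis of $\omega_A$. Pulling back $b$, we obtain
$$b(A,\eta) \in \Triv(L,A[p]).$$

\begin{lemma} \label{lemma:scale}
For $t \in L^{\times}$, we have $b(A,t\eta) - b(A,\eta) = \pm \kappa \cup (t)$, where $(t)$ is the Kummer class. The sign is independent of $L$, $A$, $\eta$ and $t$.
\end{lemma}

\begin{proof}
Regard $\cT$ as the complement of the zero section in the total space of $\omega$. The residue of $b$ along the zero section lies in $H^1(\cX_k,\Lambda(-1)) = H^1(k,\Lambda(-1))$. Its cup product with $\lambda$ is $\pm c(\cV)$, so it equals $\pm\kappa$. Now restrict to the fibre over $A$, which $\eta$ identifies with $\mathbf{G}_{m,L}$. The class $b - b(A,\eta) \in H^2(\mathbf{G}_{m,L})$ has residue $\pm\kappa$ at $0$ and vanishes at $1$. It is therefore the cup product of $\pm\kappa$ with the Kummer class of the coordinate.
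\end{proof}

\subsection{Integral models}
At the prime $\ell$, we use the following consequence of the comparison theorem of Fontaine--Messing and Kato \cite{FM,Kato}. See \cite{LL} for a sharper result.

\begin{lemma} \label{lemma:FM}
Let $Y$ be a smooth proper scheme over $W = W(\overline{\F}_\ell)$, with geometric fibres $Y_{\bar{s}}$ and $Y_{\bar{\xi}}$. For $i \le 3$, the specialization map $H^i(Y_{\bar{s}}) \rightarrow H^i(Y_{\bar{\xi}})$ is injective. The same holds for the stack $\cX_W$.
\end{lemma}

\begin{proof}
Put $r = \ell-2 \ge 3$, and let $H^i_{\mathrm{cris}}$ be the crystalline cohomology of $Y$ over $W/n$. For $i \le r$, the comparison theorem gives an isomorphism, compatible with products,
$$H^i(Y_{\bar{\xi}},\Lambda(r)) \simeq \mathrm{Fil}^r(A_{\mathrm{cris}} \otimes_W H^i_{\mathrm{cris}})^{\varphi_r = 1}.$$
It sends the specialization of $x \in H^i(Y_{\bar{s}}) = (H^i_{\mathrm{cris}})^{\varphi=1}$, twisted by a generator of $\Lambda(r)$, to $t^r \otimes x$, where $t$ is Fontaine's period. This is nonzero for $x \ne 0$, because $A_{\mathrm{cris}}$ is flat over $W$ and $t^r \notin \ell A_{\mathrm{cris}}$.

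For the stack, let $G = \Sp_{2g}(\F_p)$. Apply Serre's construction \cite[\S20]{Ser} to a large multiple of the regular representation of $G$ over $W$. This gives a smooth complete intersection $Z/W$ of relative dimension $4$ on which $G$ acts freely. By the Artin--Schreier sequence, $H^i(Z_{\bar{s}}) = 0$ for $1 \le i \le 3$. So $H^i(\cX_{\bar{s}})$ injects into $H^i(Y_{\bar{s}})$ for $i \le 3$, where $Y = (X \times Z)/G$. The assertion for $\cX$ now follows from the assertion for $Y$.
\end{proof}

\begin{lemma} \label{lemma:local}
For each finite place $w$ of $k$, there is a class $a_w \in H^2(k_w)$ with the following property. Let $L/k_w$ be finite, let $A/L$ be semistable and principally polarized of dimension $g$, and let $\eta$ be a normalized generator of $\omega_A$. Assume that $A[p]$ is unramified if $w \nmid p$, and that $A$ is ordinary if $w \mid p$. Then
$$b(A,\eta) - b^{\ur} = a_w|_L.$$
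Moreover, $\kappa$ is unramified at $w$ if $w \nmid p\ell$, and it is trivial over $k_w$ if $w \mid \ell$.
\end{lemma}

\begin{proof}
Let $R$ be the ring of integers of $k_w$. We write $s$ for its closed point and $\bar{s}$ for a geometric point over $s$.

Suppose first that $w \nmid p$. Since $X$ is proper and $A[p]$ is unramified, $(A,\eta)$ extends to an $\cO_L$-point of $\cT$. The pullback of any trivialization on $\cT_R$ along this point restricts to $b^{\ur}$ over $L$. So it suffices to find a trivialization on $\cT_R$ which differs from $b$ on $\cT^{\circ}_{k_w}$ by a constant.

\smallskip
\emph{The case $w \nmid p\ell$.} By smooth and proper base change and the Gysin sequence, $H^1(\cT_{\bar{s}}) = 0$. So the residue of $b$ along the special fibre lies in $H^1(s,\Lambda(-1))$. It is therefore the residue of a constant $a_w \in H^2(k_w)$, and $b - a_w$ extends to $\cT_R$. Also, $\kappa \cup \lambda = c(\cV)$ extends to $\cX_R$, so its residue $\partial\kappa \cdot \lambda$ is zero. As $\lambda$ has order $n$ on $\cX_{\bar{s}}$, we get $\partial\kappa = 0$.

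\smallskip
\emph{The case $w \mid \ell$.} Here $k_w$ is unramified over $\Q_\ell$, so $\Lambda(-1)$ has no inertia invariants. By Lemma~\ref{lemma:top}, the geometric generic fibre of $\cX$ has no inertia invariants in $H^1$ or $H^2$. Lemma~\ref{lemma:FM} then gives $H^1(\cX_{\bar{s}}) = H^2(\cX_{\bar{s}}) = 0$. Using proper base change and Lemma~\ref{lemma:FM} again, we obtain injections
$$H^3(\cX_R) = H^3(\cX_s) \hookrightarrow H^3(\cX_{\bar{s}}) \hookrightarrow H^3(\cX_{\C}).$$
So $c(\cV) = 0$ on $\cX_R$, by Lemma~\ref{lemma:top}. Cup product with $\lambda$ is injective on $H^1(k_w,\Lambda(-1))$, so $\kappa$ is trivial over $k_w$. A trivialization on $\cX_R$ differs from $b$ on $\cT^{\circ}_{k_w}$ by an element of $H^2(\cT^{\circ}_{k_w})$. By~\eqref{eq:gysin}, this group is $H^2(k_w)$.

\smallskip
\emph{The case $w \mid p$.} Now $R = \Z_p[\zeta_p]$ and $s = \Spec \F_p$. We show that $a_w = 0$ works. Let $\cT'$ be the torsor of bases of $\omega$ over $\cAbar_R$. Consider the stack over $\cT'$ which classifies subgroups $H \subset \cG$ that are \'etale locally isomorphic to $\mu_p^g$. It is representable and \'etale over $\cT'$, because subgroups of multiplicative type of a smooth commutative group lift uniquely along nilpotent thickenings \cite[IX.3]{SGA3}. In characteristic $p$, such an $H$ exists exactly when $\cG$ is ordinary, and it is then the kernel of Frobenius. So the special fibre of this stack is the ordinary locus of $\cT'_s$. Let $\cY$ be the connected component which contains it.

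The Cartier dual $\cW$ of $H$ is a local system on $\cY$. Away from the boundary, $H$ is isotropic for the Weil pairing, since this is an open and closed condition which holds in characteristic $p$. On the generic fibre, away from the boundary, we therefore have an exact sequence
$$0 \rightarrow \cW^{\vee} \rightarrow \cV \rightarrow \cW \rightarrow 0,$$
where we have used $\zeta_p$ to trivialize $\mu_p$. By normality it extends to $\cY_{k_w} \times_{\cAbar} \cX$. This stack has the same cohomology as $\cY_{k_w}$, because it is obtained by extracting $p$th roots of divisors. So by~\eqref{eq:add}, we may regard $b$ as a trivialization of $c(\cW \oplus \cW^{\vee})$ on $\cY_{k_w}$. As such it has a residue
$$r \in H^1(\cY_s,\Lambda(-1)).$$

We now compute this group. Since $p \equiv -1 \bmod n$, we have $\Lambda(-1) \simeq \mu_n$ over $\F_p$, and $H^1(\F_p,\mu_n) = 0$. So the group embeds in $H^1(\cY_{\bar{s}},\mu_n)$. As in the first case, $H^1(\cT'_{\bar{s}}) = 0$. The complement of $\cY_{\bar{s}}$ in $\cT'_{\bar{s}}$ is an irreducible divisor. Indeed, the non-ordinary locus of $\cA_{\bar{s}}$ is irreducible for $g \ge 2$ by \cite{CO}, and every boundary divisor is generically ordinary. Hence $H^1(\cY_{\bar{s}},\mu_n)$ has order at most $n$. On the other hand, $\Ha/\eta^{p-1}$ is a unit on $\cY_s$, and its Kummer class has order $n$ on each geometric fibre $\Gm$. Therefore $r$ is a multiple of this Kummer class.

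The pair $(A,\eta)$ defines an $\cO_L$-point of $\cT'$ \cite[IV.5.7]{FC}, which lifts to $\cY$ by Hensel's lemma. Because $\eta$ is normalized, $r$ vanishes at its closed point. So $b(A,\eta)$, regarded as a trivialization of $c(\cW \oplus \cW^{\vee})$, has no residue and extends over $\cO_L$. It is therefore $b^{\ur}$.
\end{proof}

\subsection{Cohomological obstructions}
Using $\zeta$, we regard the restriction of $\kappa$ to $G_E$ as a character with values in $\Lambda$. We shall check in Lemma~\ref{lemma:F} that it cuts out $F$. The isomorphism of Theorem~\ref{thm:main} is this character, up to a universal sign.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both sides are additive in $A$, and both are multiplied by the degree under extension of $K$. So we may replace $A$ by $A^4$ and assume that $g \ge 4$, and we may adjoin $\zeta_p$ to $K$. At a bad place $v \nmid p$, inertia acts on $A[p]$ through a tame group of order dividing $p$. After adjoining the $p$th root of an element which is a uniformizer at all these places, we may assume that $A[p]$ is unramified outside $p$.

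Choose a global form $\eta$ and normalized local generators $\eta_v$, and put $t_v = \eta/\eta_v$. We compute $\CS(A[p])$ using the trivialization $b(A,\eta)$. Lemmas~\ref{lemma:scale} and~\ref{lemma:local} give
$$\CS(A[p]) = \pm \sum_v \inv_v(\kappa \cup (t_v)) + \sum_w \sum_{v \mid w} \inv_v(a_w|_{K_v}).$$
By class field theory, the first sum is $\pm\kappa(\Art_K(h(A)))$. For each $w$, the projection formula shows that the inner sum in the second term is the invariant of
$$a_w \cup N_{K/k}(\zeta) \in H^2(k_w,\mu_n).$$
This is zero, because $k$ contains no nontrivial $n$th root of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
The modules $A[p]$ and $A^{\vee}[p]$ have the same semisimplification, and $(A \times A^{\vee})^4$ has a principal polarization by Zarhin's trick. So we may assume that $A$ is principally polarized. By Theorem~\ref{thm:main} and~\eqref{eq:res}, it is enough to show that $A$ becomes semistable over an extension of degree prime to $\ell$.

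Let $\Phi_v$ be the finite monodromy group at $v$, that is, the quotient of inertia which acts faithfully on the special fibre $\cG_v$ of the semiabelian model \cite[IX.4]{SGA7}. If $v \nmid p$, then $A$ is semistable over $K_v(A[p])$, so $|\Phi_v|$ is prime to $\ell$. Suppose that $v \mid p$. An automorphism of $\cG_v$ of order $\ell$ acts nontrivially on the Lie algebra. Since $\cG_v$ is ordinary, it then acts nontrivially on the character group $\cW$ of the kernel of Frobenius. But $\cW^{\vee} \otimes \mu_p$ is an inertia submodule of $A[p]$. So again $|\Phi_v|$ is prime to $\ell$.

The kernel of the map from inertia to $\Phi_v$, together with a lift of Frobenius, generates a subgroup of $G_{K_v}$ of index $|\Phi_v|$. Over its fixed field $A$ is semistable. By weak approximation, there is an extension of $K$ of degree prime to $\ell$ whose completions above each bad $v$ are copies of that field.
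\end{proof}

\subsection{Other cases where the invariant can be computed}
Over function fields the Hasse invariant plays no part. For $w \nmid p\ell$, the identity $c(\cV) = \kappa \cup \lambda$ holds on all of $\cX_R$. Indeed, the kernel of restriction to the generic fibre is the image of $H^1(\cX_s,\Lambda(-1)) = H^1(s,\Lambda(-1))$. This image is zero, since every element of the latter group is the residue of a constant.

Now let $Z$ be a smooth projective geometrically connected curve over $\F_q$, with $q \equiv 1 \bmod pn$. Let $A$ be a principally polarized abelian variety over $\F_q(Z)$ with $A[p]$ unramified. Replacing $A$ by $A^4$ if necessary and pulling back along $Z \rightarrow \cX$, we get
$$c(A[p]) = \deg(\omega_A)\,\kappa \quad \text{in } H^3(Z) = H^1(\F_q,\Lambda(-1)).$$
So if Frobenius generates $\Gal(F/E)$, the Galois module $A[p]$ determines the height of $A$ modulo $n$.

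\section{Computation}

It remains to identify $\kappa$, and to produce representations whose invariant is not zero.

\subsection{The class $\kappa$ at $p$}

\begin{lemma} \label{lemma:F}
The character $\kappa|_{G_E}$ cuts out a cyclic extension $F/E$ of degree $n$, totally ramified above $p$ and unramified elsewhere. It is the unique extension with the properties listed before Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:local}, $\kappa|_{G_E}$ is unramified outside $p$. The action of $\Gal(E/\Q)$ is the required one, because $\kappa$ comes from $H^1(\Q,\Lambda(-1))$.

Let $I$ be the absolute Galois group of $\Q_p^{\ur}$, and let $J/\Q_p^{\ur}$ be the Jacobian of the curve $v^2 = u^n+1$. It has good reduction, and $C$ acts on it through $u \mapsto \zeta u$, preserving the polarization. The generator of $C$ acts on differentials with eigenvalues $\zeta^a$, for $1 \le a \le (n-1)/2$.

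Since $p \equiv -1 \bmod n$, the $p$-divisible group of $J$ is a product of groups $J_a$ of height two and dimension one. Each has an action of $\Z_{p^2}$ inducing the standard action on the Lie algebra, and the generator of $C$ acts on $J_a$ as $\zeta^a$. These are Lubin--Tate groups. So $I$ acts on every $J_a[p]$ through the same surjective character $I \rightarrow \F_{p^2}^{\times}$. Let $x \in H^1(I)$ be its projection to $C$. Choosing $\zeta \in \Z_{p^2}$ to lift the chosen generator of $C \subset \F_{p^2}^{\times}$, we find in $H^3(C \times I)$ that
$$c(J[p]) = \sum_{a=1}^{(n-1)/2} (ay+x) \cup \beta(ay+x).$$
The K\"unneth component of this class in $H^1(I) \otimes H^2(C)$ is
$$\frac{n^2-1}{8}\; x \cup \beta y,$$
which has order $n$. By Theorem~\ref{thm:universal}, applied to $S = BC \times \Spec \Q_p^{\ur}$, the class $c(J[p])$ is a cup product with $\kappa|_I$. Hence $\kappa|_I$ has order $n$.

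For uniqueness, let $\kappa'$ be the character of another such extension. Tame inertia is procyclic, so some $\kappa' - m\kappa$ is unramified at one prime above $p$. By equivariance, it is then unramified everywhere. So it factors through the eigenspace of the $\ell$-part of the class group of $E$ for the inverse of the Teichm\"uller character. For $\Q(\zeta_\ell)$, this eigenspace vanishes by Herbrand's theorem, since $B_2 = 1/6$. It then vanishes for $E$ by Nakayama's lemma in the cyclotomic tower \cite[\S6.3, \S13.3]{Was}. Thus $\kappa' = m\kappa$.
\end{proof}

\subsection{Twists with nonzero invariant} \label{sec:twists}
Now let $g \ge 1$ be arbitrary, and put $\Gamma = \GSp_{2g}(\F_p)$. Say that a local representation with cyclotomic similitude character is \emph{realized} if the corresponding twist of the Siegel modular variety has a point. These twists are smooth and geometrically irreducible. By the Lang--Weil estimates and Hensel's lemma, there is a constant $q_0 > p$ such that every unramified representation is realized in residue characteristic greater than $q_0$.

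\begin{lemma} \label{lemma:exist}
There are a finite extension $K/F$, in which the places above $p$ split completely, and a surjective $\rhobar: G_K \rightarrow \Gamma$ with cyclotomic similitude character, such that:
\begin{enumerate}
\item $\rhobar$ is unramified outside $p$ and is realized at every place;
\item above $p$, it is realized by the $g$th power of an elliptic curve with good ordinary reduction;
\item $\CS(\rhobar)$ generates $\Z/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $F \cap \Q(\zeta_p) = \Q$, because the ramification indices of $p$ in these fields are $n$ and $p-1$. We prescribe representations at a finite set $S$ of places of $F$, as follows.
\begin{itemize}
\item At each place above $p$, take the $p$-torsion of the $g$th power of an elliptic curve with good ordinary reduction.
\item For each conjugacy class of $\Gamma$, choose a new place of residue characteristic greater than $q_0$ whose norm is congruent modulo $p$ to the similitude factor of the class. Take the unramified representation with that Frobenius.
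\item Choose one more place $w$, of residue characteristic greater than $q_0$ and of norm $1$ modulo $pn^2$. Take the Kummer character of a uniformizer $\pi$, with values in $C \subset \SL_2(\F_p) \subset \Sp_{2g}(\F_p)$.
\end{itemize}

\emph{Step 1.} Let $U$ be the locus where $\Gamma$ acts freely in a faithful linear representation over $F$. Let $\Gamma$ act on $F(\zeta_p)$ through the similitude character. The variety $(U \times \Spec F(\zeta_p))/\Gamma$ is smooth and geometrically irreducible. Its points over a field give representations with cyclotomic similitude character. By Hilbert's Theorem~90, they give all of them. Over a local field, the representation is a locally constant function of the point.

Moret-Bailly's theorem \cite[Th\'eor\`eme~1.3]{MB} says that a smooth geometrically irreducible variety has a point over a finite extension in which $S$ splits completely, lying in prescribed nonempty open sets at all places above $S$. We thus obtain $K_1/F$, in which $S$ splits completely, and $\rhobar: G_{K_1} \rightarrow \Gamma$ with the prescribed restrictions. Its image meets every conjugacy class, so it is surjective. It remains so over any extension in which the places of the second kind split.

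\emph{Step 2.} Consider the finitely many places of $K_1$ not above $S$ at which $\rhobar$ is ramified or the residue characteristic is at most $q_0$. Choose $K_2/K_1$, split completely above $S$, such that at all places above these both $\rhobar$ and the $p$-torsion of some fixed elliptic curve become trivial. Then $\rhobar|_{G_{K_2}}$ is realized except possibly at the places $w_1,\dots,w_r$ above $w$. Apart from these places, it is unramified outside $p$.

\emph{Step 3.} Let $u_1$ be a unit of $F_w$ which generates the multiplicative group of the residue field, and put $u_i = 1$ for $i > 1$. Choose $K/K_2$ of degree $n$, split completely at the other places above $S$, whose completion at $w_i$ is
$$L_i = F_w(\varpi_i), \qquad \pi = u_i \varpi_i^n.$$
Over $L_i$, the representation $\rhobar$ is unramified. So (1) and (2) hold, and $\rhobar|_{G_K}$ is admissible.

We compute $\CS(\rhobar|_{G_K})$ from a trivialization $b$ defined over $K_2$. Let $v$ be a place of $K_2$ other than the $w_i$. Then $b - b_v^{\ur}$ is defined over $K_{2,v}$, so the places above $v$ contribute $n \inv_v(b - b_v^{\ur}) = 0$. At $w_i$, restriction from $F_w$ to $L_i$ kills $H^2(F_w)$. So there we may replace $b$ by any trivialization defined over $F_w$.

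For $a$ in $F_w^{\times}$ or $L_i^{\times}$, write $\widetilde{\chi}_a$ for its Kummer character with values in $\Z/n^2$, and $\chi_a$ for the reduction modulo $n$. Fix a set-theoretic section $j: \Z/n \rightarrow \Z/n^2$. The cochain
$$b_a = \chi_a \cup \frac{\widetilde{\chi}_a - j \circ \chi_a}{n}$$
has coboundary $\chi_a \cup \beta\chi_a$. Thus $b_\pi$ is a trivialization over $F_w$. Over $L_i$, we have $\chi_\pi = \chi_{u_i}$ and $\widetilde{\chi}_\pi = \widetilde{\chi}_{u_i} + n\widetilde{\chi}_{\varpi_i}$. The cochain $b_{u_i}$ is unramified, so it represents $b^{\ur}$. Hence
$$b_\pi - b^{\ur} = \chi_{u_i} \cup \chi_{\varpi_i}.$$
The invariant of this class is the tame symbol of $u_i$ and $\varpi_i$. It is a generator of $\Z/n$ for $i=1$, and it is zero for $i>1$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hasse}]
Take $K$ and $\rhobar$ as in Lemma~\ref{lemma:exist}. Then (1) holds. In the situation of (2), additivity, equation~\eqref{eq:res} and Theorem~\ref{thm:obs} give
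$$[K':K]\,\CS(\rhobar) = \CS(A[p]) - \CS(B[p]) = 0,$$
so $n$ divides $[K':K]$.

For (3), suppose that $[K':K] < n$, and that $A/K'$ has the same semisimplified $p$-torsion as $\rhobar|_{G_{K'}}$. Then $A$ has dimension $g$, and $A[p]$ is admissible. Let $v \mid p$ be a place of $K'$. The variety $A$ is semistable over $K'_v(A[3])$, whose absolute ramification index is less than
$$n^2\,|\GL_{2g}(\F_3)| < p-1.$$
The Jordan--H\"older factors of $A[p]$ under inertia are trivial or cyclotomic. Below ramification index $p-1$, a finite flat group scheme is determined by its generic fibre \cite[\S3.3]{Ray}. So, over the strict henselization, the finite part of the $p$-torsion of the semiabelian model is an iterated extension of copies of $\Z/p$ and $\mu_p$. Thus $A$ is potentially ordinary at $v$. Theorem~\ref{thm:obs} now gives $[K':K]\,\CS(\rhobar) = 0$, a contradiction.
\end{proof}

\end{document}
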